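\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=160mm,textheight=220mm]{geometry}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\AAA}{\mathrm{A}}
\let\tensor=\otimes
\let\minus=\smallsetminus

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{theorem*}{Theorem}
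\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}

\begin{document}

\title{The image of the Grothendieck ring of varieties\\ and class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
  Determinants of Frobenius are used to construct a finiteness obstruction
  for motives, with values in the rational numbers modulo a class number.
  Over every infinite finitely generated field, including $\QQ$, it shows
  that the Grothendieck ring of varieties does not surject onto the
  Grothendieck ring of Chow motives with rational coefficients, even after
  inverting the affine line.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The passage from varieties to motives involves two operations, cutting and
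pasting on the one hand, and taking retracts on the other. In his letter to
Serre of August 16, 1964, Grothendieck introduced a ring of varieties and a
ring of motives, and asked how far the homomorphism between them is from being
bijective \cite{gs.letters}. Let $\LL$ be the class of the affine line, and
let $\Mot_k$ be the category of Chow motives with rational coefficients over a
field $k$. In today's form \cite{gillet-soule, gillet-soule.2}, the
homomorphism is
\[ \chi\colon K_0(\Var_k)[\LL^{-1}]\rightarrow K_0(\Mot_k). \]
It is known not to be injective in general \cite[Proposition 7.9]{nicaise}.
The present paper concerns the other half of the question: whether retracts
produce any new classes.

\begin{theorem*}\label{intro:main}
  Let $k$ be an infinite finitely generated field of any characteristic. Then
  $\chi$ is not surjective. Every finite abelian group is a subquotient of
  its cokernel.
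\end{theorem*}

See Theorem~\ref{thm:main} and Corollary~\ref{cor:motives} for more precise
versions. The missing classes are of the form $[h^1(A)]$ for abelian varieties
$A$, and they are already missed in $\ell$-adic cohomology. This leads to a
statement in which no motives appear (Theorem~\ref{thm:rationals}).

\begin{theorem*}\label{intro:rationals}
  There is an abelian variety of dimension $66$ over $\QQ$ whose $L$-function
  is not, even up to finitely many Euler factors, a finite product
  $\prod_i\zeta(X_i,s+j_i)^{\pm1}$, where the $X_i$ are schemes of finite type
  over $\ZZ$ and the $j_i$ are integers.
\end{theorem*}

For effective motives, with $\LL$ not inverted, there is an easy obstruction.
In characteristic zero the weight zero part of the class of a variety is a
virtual permutation representation, and not every Artin motive is one
\cite[Exercise 13.4]{serre.rep}. This obstruction disappears after
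multiplication by $\LL$. I know of no earlier result deciding the surjectivity
of $\chi$ over any field.

A related point of view is due to R\"ondigs \cite{roendigs}. He applies
Waldhausen's $K$-theory to motivic spectra, and shows in characteristic zero
that the classes coming from $K_0(\Var_k)[\LL^{-1}]$ are exactly the classes
of finite cell objects. Allowing retracts of such objects gives a group which
may be larger. The surjectivity of $\chi$ thus becomes a finiteness problem in
the sense of Wall \cite{wall}. The proof below uses an additive invariant
that is defined on all retracts but constrained on finite objects.
The constraint is modelled on
the following result from \cite{hecke}.

\begin{theorem*}[Hecke]
  Let $D>3$ be a prime with $D\equiv 3 \bmod 4$. The two irreducible
  representations of $\mathrm{PSL}_2(\FF_D)$ of dimension $(D-1)/2$ occur in
  the holomorphic differentials on the modular curve $X(D)$ with
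  multiplicities whose difference is the class number of $\QQ(\sqrt{-D})$.
\end{theorem*}

Theorem~\ref{thm:slope} below is a counterpart for the $p$-adic valuation of
the determinant of Frobenius. It holds for every action of a finite group on a
variety over a finite field, with no assumption on singularities or tameness.
This generality is what allows one to treat number fields, since nothing can
be assumed about the reduction of the varieties in a hypothetical relation.

Class numbers also constrain equivariant signatures, by work of Ewing
\cite{ewing}, and the Hodge types of equivariant determinants of cohomology
are computed in \cite{maillot-roessler, fresan}. That determinants of
Frobenius are governed by Gauss sums is the theme of \cite{saito, cept} in the
tame case and of \cite{fkm} for wild covers of curves. Product formulas for
arbitrary sheaves in higher dimension are given in \cite{guignard, takeuchi},
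and Takeuchi notes their use for $p$-adic valuations. The new point here is
the divisibility. It is proved by induction on the dimension, alternating
between Laumon's product formula and de Jong's alterations. Finite fields and
algebraically closed fields are not reached by this method; see
Remark~\ref{rem:limits}.

\section{Finite classes}
\label{sec:finite}

A {\em variety\/} over a field $k$ is a separated $k$-scheme of finite type.
If $G$ is a finite group, a $G$-{\em variety\/} is a variety with an action of
$G$ by $k$-automorphisms. Let $\ell$ be a prime invertible in $k$, and set
$\Lambda=\overline{\QQ}_\ell$. Let $R(k,G)$ be the Grothendieck ring of
continuous finite-dimensional $\Lambda$-representations of $G\times\Gal_k$. It
contains the ring $R(G)$ of virtual characters of $G$. The group $G$ is
omitted from the notation if it is trivial. For $V\in R(k,G)$ and
$\omega\in R(G)$ set
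\[ V[\omega]=(V\tensor\omega)^G\in R(k). \]
A $G$-variety $X$ has a class
\[ \HH(X)=\sum_i(-1)^i[H^i_c(X_{\bar k},\Lambda)]\in R(k,G). \]
The class $\HH(\Aff^1)=[\Lambda(-1)]$ is again denoted $\LL$. It is
invertible, so that there is a ring homomorphism
$\HH\colon K_0(\Var_k)[\LL^{-1}]\rightarrow R(k)$.

\begin{defn}\label{def:finite}
  Let $\Fin_d(k,G)\subset R(k,G)$ be the subgroup generated by the classes
  $\LL^j\HH(X)$, where $j\in\ZZ$ and $X$ is a $G$-variety of dimension at most
  $d$. Set $\Fin_{-1}(k,G)=0$. A class is {\em finite\/} if it lies in
  $\Fin_d(k,G)$ for some $d$.
\end{defn}

The finite classes in $R(k)$ form the image of $K_0(\Var_k)[\LL^{-1}]$.

\begin{lemma}\label{lem:devissage}
  Let $d\geq0$.
  \begin{enumerate}
  \item\label{item:open} If $U$ is a dense $G$-stable open subscheme of a
    $G$-variety $X$ of dimension $d$, then
    $\HH(X)-\HH(U)\in\Fin_{d-1}(k,G)$.
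  \item\label{item:gen} The group $\Fin_d(k,G)$ is generated by
    $\Fin_{d-1}(k,G)$ and the classes $\LL^j\Ind_{G_0}^G\HH(X_0)$, where
    $G_0\subset G$ and $X_0$ is an integral affine $G_0$-variety of dimension
    $d$.
  \item\label{item:ops} The subgroups $\Fin_d$ are preserved by inflation, by
    induction from subgroups, and by taking invariants under a normal
    subgroup.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The class $\HH$ is additive and ignores nilpotents, which gives
  statement~\ref{item:open}. A reduced $G$-variety contains a dense $G$-stable
  affine open subscheme whose irreducible components are disjoint. To find
  one, remove the intersections of the components, choose a dense affine open
  subscheme, and intersect its translates. Since
  $\HH(G\times^{G_0}X_0)=\Ind_{G_0}^G\HH(X_0)$, statement~\ref{item:gen}
  follows, as does the assertion on induction. In particular $\Fin_d$ is
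  generated by twists of classes of affine $G$-varieties $X$. For these,
  $\HH(X)^N=\HH(X/N)$ for every normal subgroup $N$. The assertion on
  inflation is clear.
\end{proof}

\begin{lemma}\label{lem:rational}
  Let $\kappa$ be a finite field. The virtual character of $G$ underlying a
  finite class in $R(\kappa,G)$ has values in $\ZZ$.
\end{lemma}

\begin{proof}
  An automorphism of finite order of a variety over $\bar\kappa$ has an
  integer trace on the alternating sum of the compactly supported cohomology
  groups \cite[Proposition 3.3]{deligne-lusztig}.
\end{proof}

\section{Specialization}
\label{sec:specialization}

A {\em local field\/} is a complete discretely valued field $F$ with finite
residue field $\kappa$, of characteristic $p\neq\ell$. The characteristic of
$F$ may be $0$ or $p$. Let $\OO$ be its ring of integers, $\val$ its
normalized valuation, and $I=I_F\subset\Gal_F$ the inertia group. By
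Grothendieck's monodromy theorem \cite[Appendix]{serre-tate}, $I$ acts through
a finite quotient on every irreducible representation $V$ of $G\times\Gal_F$.
Sending such a $V$ to $V^I$ defines a homomorphism
\[ \Psi\colon R(F,G)\rightarrow R(\kappa,G). \]
It commutes with multiplication by $\LL$ and with the operations in
Lemma~\ref{lem:devissage}(\ref{item:ops}). Every representation $V$ satisfies
\begin{equation}\label{eq:inertia}
  \sum_i(-1)^i[H^i(I,V)]=(1-\LL)\,\Psi(V).
\end{equation}
Indeed, both sides are additive, and for irreducible $V$ the only cohomology
groups are $H^0(I,V)=V^I$ and $H^1(I,V)=V^I(-1)$.

The aim of this section is to show that $\Psi$ preserves finite classes. The
main input is \cite[Theorem 5.13 and Corollary 5.15]{dejong}, which is used in
a similar way to study local monodromy in \cite{ochiai, vidal, zheng}. A
strict normal crossings divisor with an action of $G$ is $G$-{\em strict\/} if
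each irreducible component $Y_a$ satisfies $gY_a=Y_a$ or
$gY_a\cap Y_a=\emptyset$ for every $g\in G$.

\begin{theorem}[de Jong]\label{thm:dejong}
  Let $\mathcal{X}$ be an integral scheme, projective and flat over $\OO$,
  with an action of a finite group $G$ over $\OO$. Let
  $Z\subsetneq\mathcal{X}$ be closed and $G$-stable. There exist a surjection
  $G'\rightarrow G$ of finite groups, a regular integral $G'$-scheme
  $\mathcal{X}'$, and an equivariant alteration
  $\mathcal{X}'\rightarrow\mathcal{X}$ with the following properties. The
  extension $F(\mathcal{X})^G\subset F(\mathcal{X}')^{G'}$ of invariant
  function fields is purely inseparable, and the preimage of $Z$ is contained
  in a $G'$-strict normal crossings divisor.
\end{theorem}

\begin{proposition}\label{prop:specialization}
  The homomorphism $\Psi$ maps $\Fin_d(F,G)$ to $\Fin_d(\kappa,G)$.
\end{proposition}

\begin{proof}
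  Use induction on $d$, for all groups at once. By Lemma~\ref{lem:devissage}
  it suffices to consider $\HH(X)$, where $X$ is integral and affine of
  dimension $d$, and $G$ acts faithfully. Choose an immersion
  $X\rightarrow\PP^r_F$. Its translates give an equivariant immersion of $X$
  into the generic fiber of $\prod_{g\in G}\PP^r_{\OO}$. Let $\mathcal{X}$ be
  the closure. Apply Theorem~\ref{thm:dejong} with $Z$ the special fiber. Let
  $X'$ be the generic fiber of $\mathcal{X}'$, and let $N$ be the kernel of
  $G'\rightarrow G$.

  The group $G$ acts faithfully on $F(X')^N$ and on its subfield
  $F(X)\cdot F(X')^{G'}$, with the same fixed field. Hence these two fields
  coincide, and $F(X')^N$ is purely inseparable over $F(X)$. There is then a
  dense $G$-stable affine open $U\subset X$ whose preimage $U'\subset X'$ is
  finite over $U$, and such that $U'/N\rightarrow U$ is a universal
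  homeomorphism. Therefore $\HH(U)=\HH(U')^N$. By Lemma~\ref{lem:devissage},
  \[ \HH(X)-\HH(X')^N\in\Fin_{d-1}(F,G), \]
  and it remains to prove that $\Psi\HH(X')\in\Fin_d(\kappa,G')$.

  The reduced special fiber $Y=\bigcup_aY_a$ of $\mathcal{X}'$ is a
  $G'$-strict normal crossings divisor of dimension $d$. Let
  $j\colon X'\hookrightarrow\mathcal{X}'$ be its complement. Gabber's purity
  theorem \cite[Expos\'e XVI]{ilo} provides canonical isomorphisms
  \[ R^1j_\ast\Lambda\cong\bigoplus_a\Lambda_{Y_a}(-1)\quad\text{and}\quad
     R^mj_\ast\Lambda\cong\textstyle\bigwedge^mR^1j_\ast\Lambda\qquad(m\geq 0).\]
  Let $Y^{(r)}$ be the locus of points on exactly $r$ components. It is the
  disjoint union of strata $Y_J^\circ$, where $J$ is the set of components
  passing through the stratum. By $G'$-strictness, the stabilizer of a
  nonempty stratum $Y_J^\circ$ fixes every element of $J$. Hence the compactly
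  supported cohomology of $Y^{(r)}$ with coefficients in $R^mj_\ast\Lambda$
  has class $\binom{r}{m}\LL^m\HH(Y^{(r)})$ in $R(\kappa,G')$.

  Let $F^{\mathrm{ur}}$ be the maximal unramified extension of $F$. The class
  of the cohomology of $X'_{F^{\mathrm{ur}}}$ can now be computed in two ways,
  by the Hochschild--Serre spectral sequence together with~(\ref{eq:inertia}),
  and by proper base change. The result is
  \[ (1-\LL)\,\Psi\HH(X')=\sum_{r\geq1}(1-\LL)^r\,\HH(Y^{(r)}). \]
  Multiplication by $\LL$ permutes the basis of irreducible representations of
  $R(\kappa,G')$ without finite orbits, so $1-\LL$ is not a zero divisor. Thus
  \[ \Psi\HH(X')=\sum_{r\geq1}(1-\LL)^{r-1}\,\HH(Y^{(r)}), \]
  which lies in $\Fin_d(\kappa,G')$.
\end{proof}

Replacing $X$ by a base change gives access to the other isotypic parts for
the inertia group.

\begin{corollary}\label{cor:twist}
  Let $F'/F$ be a finite Galois extension with group $\Gamma$, and let $X$ be
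  a $G$-variety over $F$ of dimension at most $d$. There exists
  $\Xi\in\Fin_d(\kappa,G\times\Gamma)$ such that
  \[ \Psi\bigl(\HH(X)[\omega]\tensor\theta\bigr)=\Xi[\omega\boxtimes\theta] \]
  for all $\omega\in R(G)$ and $\theta\in R(\Gamma)$. On the left hand side,
  $\theta$ is regarded as an element of $R(F)$.
\end{corollary}

\begin{proof}
  View $X_{F'}$ as a $(G\times\Gamma)$-variety over $F$, and set
  $\Xi=\Psi\HH(X_{F'})$. Proposition~\ref{prop:specialization} applies to it.
  One has $\HH(X_{F'})=\HH(X)\tensor\HH(\Spec F')$. The second factor is the
  two-sided regular representation $\sum_\tau\tau^\vee\boxtimes\tau$ of
  $\Gamma\times\Gal_F$, where $\tau$ runs through the irreducible
  representations of $\Gamma$. Hence $\HH(\Spec F')[\theta]=\theta$, and the
  formula follows.
\end{proof}

\section{Slopes and class numbers}
\label{sec:slopes}

Let $-D<-4$ be a fundamental discriminant, $h$ the class number of
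$\QQ(\sqrt{-D})$, and $\psi$ the associated quadratic character. It is odd and
has conductor $D$. It will also be regarded as a character of
$\widehat{\ZZ}^\times=\Gal(\QQ^{\mathrm{ab}}/\QQ)$. Fix a prime $p\neq\ell$
with $\psi(p)=1$. Fix also an isomorphism of fields
$\Lambda\cong\overline{\QQ}_p$, and let $v\colon\Lambda^\times\rightarrow\QQ$
be the resulting valuation with $v(p)=1$.

\begin{defn}\label{def:slope}
  Let $\kappa$ be a field with $q=p^f$ elements and geometric Frobenius
  $\varphi$. The {\em slope\/} of $V\in R(\kappa)$ is
  \[ s(V)=v\bigl(\det(\varphi\,\vert\,V)\bigr)/v(q)\in\QQ. \]
  A virtual character of a finite group is {\em imaginary\/} if its values lie
  in $\QQ\cdot\sqrt{-D}$.
\end{defn}

The slope is additive, is unchanged under finite extensions of $\kappa$, and
satisfies $s(\LL V)=s(V)+\dim V$. The product of an imaginary character with a
rational-valued one is imaginary. A virtual character $\sum_\tau m(\tau)\tau$,
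written in the basis of irreducible characters, is imaginary if and only if
\begin{equation}\label{eq:imaginary}
  m(\tau^c)=\psi(c)\,m(\tau)\qquad\text{for all $\tau$ and all }
  c\in\widehat{\ZZ}^\times,
\end{equation}
where $\tau^c$ is the Galois conjugate. In particular, the multiplicities of
an imaginary character satisfy $m(\tau^\vee)=-m(\tau)$. Write $\{x\}\in[0,1)$
for the representative of $x\in\QQ/\ZZ$.

\begin{lemma}\label{lem:class-number}
  Let $m\colon\QQ/\ZZ\rightarrow\ZZ$ be finitely supported, with
  $m(cx)=\psi(c)m(x)$ for all $c\in\widehat{\ZZ}^\times$. Then
  $\sum_xm(x)\{x\}\in h\ZZ$.
\end{lemma}

\begin{proof}
  The elements of exact order $M$ form an orbit of $\widehat{\ZZ}^\times$. If
  $D\nmid M$, then $\psi$ is nontrivial on their stabilizer, and $m$ vanishes
  on them. Suppose that $D\mid M$. Dirichlet's class number formula
  $\sum_{0<a<D}\psi(a)a/D=-h$ and the vanishing of $\sum_{0<a<D}\psi(a)$ give
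  $\sum_{0<a<M'}\psi(a)a/M'=-h$ for every multiple $M'$ of $D$. By M\"obius
  inversion the orbit contributes
  \[ m(1/M)\sum_{\substack{0<a<M\\ (a,M)=1}}\psi(a)\frac{a}{M}
     =-h\cdot m(1/M)\prod_{l\mid M}\bigl(1-\psi(l)\bigr), \]
  where $l$ runs through the prime divisors of $M$.
\end{proof}

Let $F=\kappa((u))$, and choose a nonzero differential form of order $n$ over
$F$. Together with a fixed nontrivial character of $\kappa$, it determines an
additive character of $F$. Normalize the Haar measure so that $\OO$ has volume
one, and let uniformizers correspond to geometric Frobenius elements.
Deligne's local constant \cite{deligne.constantes} is then a homomorphism
$\varepsilon_0\colon R(F)\rightarrow\Lambda^\times$. Set
\[ e(V)=v(\varepsilon_0(V))/v(q). \]
The following known properties will be used. The Swan conductor is denoted
$\Sw$.

\begin{theorem}[Deligne, Dwork, Stickelberger, Laumon]\label{thm:epsilon}
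  With these conventions the following hold.
  \begin{enumerate}
  \item\label{item:unr} If $W$ is unramified, then
    $e(V\tensor W)=e(V)\dim W+\bigl(\Sw V+(n+1)\dim V\bigr)s(W)$.
  \item\label{item:wild} If $\tau$ is irreducible, has finite image, and is
    nontrivial on wild inertia, then
    $e(\tau)=\frac12(\Sw\tau+\dim\tau)+n\dim\tau$.
  \item\label{item:tame} There is a homomorphism $x$ from the group of tame
    characters of $\Gal_F$ of finite order to $\QQ/\ZZ$, whose kernel consists
    of the unramified ones, such that
    \[ e(\eta)=n+\frac1f\sum_{j=0}^{f-1}\{p^jx(\eta)\}. \]
  \item\label{item:product} Let $U\subset\Aff^1=\Spec\kappa[t]$ be dense and
    open, such that all points of $S=\PP^1\minus U$ are rational. Let
    $\mathcal{F}$ be a lisse $\Lambda$-sheaf on $U$, and let $\mathcal{F}_y$
    be its representation of the Galois group of the local field at $y\in S$.
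    With local constants taken for the form $dt$,
    \[ -s\bigl(R\Gamma_c(U_{\bar\kappa},\mathcal{F})\bigr)
       =\rk\mathcal{F}+\sum_{y\in S}e(\mathcal{F}_y). \]
  \end{enumerate}
\end{theorem}

\begin{proof}
  Statement~\ref{item:unr} is the formula for unramified twists
  \cite[Section 5]{deligne.constantes}. In statement~\ref{item:wild}, the
  constant $\varepsilon_0(\tau)$ is the product of
  $q^{(\Sw\tau+\dim\tau)/2+n\dim\tau}$ and the root number of $\tau$. The
  latter is a root of unity by a theorem of Dwork; see
  \cite[Appendice]{deligne.constantes}, \cite[Section 1]{tate.local}, and
  \cite{henniart} for a refinement. In statement~\ref{item:tame}, local class
  field theory attaches to $\eta$ a character of $\kappa^\times$. Write it as
  the $a$-th power of the Teichm\"uller character, and set $x(\eta)=a/(q-1)$.
  Up to a root of unity, $\varepsilon_0(\eta)$ is $q^n$ times the Gauss sum of
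  the inverse character, whose valuation is given by Stickelberger's theorem
  \cite[Proposition 6.13 and Lemma 6.14]{washington}.
  Statement~\ref{item:product} is the valuation of the product formula
  \cite[Th\'eor\`eme 3.2.1.1]{laumon}, applied to the extension of
  $\mathcal{F}$ by zero.
\end{proof}

\begin{theorem}\label{thm:slope}
  Let $\kappa$ be a finite field whose characteristic $p$ satisfies
  $\psi(p)=1$, and let $G$ be a finite group. If $\Xi\in R(\kappa,G)$ is a
  finite class and $\omega\in R(G)$ is imaginary, then
  $s(\Xi[\omega])\in h\ZZ$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:rational}, the integer $\dim\Xi[\omega]$ lies in
  $\QQ\cdot\sqrt{-D}$, and hence is zero. So multiplication by $\LL$ does not
  change the slope in question. The theorem will be proved for
  $\Xi\in\Fin_d(\kappa,G)$ by induction on $d$, for all $\kappa$ and $G$ at
  once. By Lemma~\ref{lem:devissage} one may assume $\Xi=\HH(Y)$ for an affine
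  $G$-variety $Y$ of dimension $d$. If $d=0$, then $\varphi$ acts with finite
  order and the slope is zero. Suppose that $d\geq1$.

  {\em Reduction to local constants.\/}
  Composing a Noether normalization of $Y/G$ with a coordinate gives a
  $G$-invariant map $g\colon Y\rightarrow\Aff^1$ all of whose fibers have
  dimension at most $d-1$. Let $U\subset\Aff^1$ be a dense open subscheme on
  which all the sheaves $R^ig_!\Lambda$ are lisse, and let $S=\PP^1\minus U$.
  By induction, $Y$ may be replaced by $g^{-1}(U)$. Then $\HH(Y)[\omega]$ is
  the class of $R\Gamma_c(U_{\bar\kappa},\mathcal{F})$ for the virtual lisse
  sheaf
  \[ \mathcal{F}=\sum_i(-1)^i(R^ig_!\Lambda\tensor\omega)^G. \]
  Enlarge $\kappa$ so that the points of $S$ are rational. For $y\in S$, let
  $F$ be the completion of $\kappa(t)$ at $y$, and let $X=Y\times_U\Spec F$.
  This is a $G$-variety over $F$ of dimension at most $d-1$. By base change,
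  $\mathcal{F}_y$ is the class $V=\HH(X)[\omega]$.

  There is a finite Galois extension $F'/F$ such that $I_{F'}$ acts trivially
  on all irreducible constituents of the groups $H^i_c(X_{\bar F},\Lambda)$.
  After enlarging $\kappa$ once more, $F'/F$ may be taken totally ramified,
  for all $y\in S$ simultaneously. By
  Theorem~\ref{thm:epsilon}(\ref{item:product}) it suffices to show that
  $\dim V=0$ and $e(V)\in h\ZZ$.

  {\em Decomposition of the local constant.\/}
  Let $\Gamma=\Gal(F'/F)$. Then $\Gal_F/I_{F'}=\Gamma\times\Gal_\kappa$, and
  $I_F$ surjects onto $\Gamma$. Therefore
  \[ V=\sum_\tau\tau\tensor W_\tau\quad\text{with}\quad
     W_\tau=\Psi(V\tensor\tau^\vee)\in R(\kappa), \]
  where $\tau$ runs through the irreducible representations of $\Gamma$.
  Corollary~\ref{cor:twist} provides $\Xi'\in\Fin_{d-1}(\kappa,G\times\Gamma)$
  with $W_\tau=\Xi'[\omega\boxtimes\tau^\vee]$ for all $\tau$. Set
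  $m(\tau)=\dim W_\tau$. The virtual character $\mu=\sum_\tau m(\tau)\tau$ of
  $\Gamma$ is given by
  \[ \mu(\gamma)=\frac{1}{\lvert G\rvert}\sum_{a\in G}
     \operatorname{tr}\bigl((a,\gamma)\,\vert\,\Xi'\bigr)\,\omega(a). \]
  It is imaginary by Lemma~\ref{lem:rational}. In particular
  $\dim V=\mu(1)=0$, and $m$ satisfies~(\ref{eq:imaginary}).
  Theorem~\ref{thm:epsilon}(\ref{item:unr}) gives
  \begin{equation}\label{eq:two-terms}
    e(V)=s\bigl(\Xi'[\omega\boxtimes\theta]\bigr)+\sum_\tau m(\tau)e(\tau),
    \quad\text{where}\quad
    \theta=\sum_\tau\bigl(\Sw\tau+(n+1)\dim\tau\bigr)\tau^\vee.
  \end{equation}

  {\em The first term.\/}
  The Swan conductor of $\tau$ is determined by the dimensions of the fixed
  spaces of the ramification subgroups. It is thus invariant under Galois
  conjugation of $\tau$, and $\theta$ has rational values. So
  $\omega\boxtimes\theta$ is an imaginary character of $G\times\Gamma$. The
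  first term in~(\ref{eq:two-terms}) lies in $h\ZZ$ by the induction
  hypothesis, applied to $\Xi'$.

  {\em The second term.\/}
  If $\tau$ is nontrivial on the wild inertia subgroup $P\subset\Gamma$, then
  $e(\tau^\vee)=e(\tau)$ by Theorem~\ref{thm:epsilon}(\ref{item:wild}). Since
  $m(\tau^\vee)=-m(\tau)$, these representations contribute zero in total. The
  remaining $\tau$ are the characters $\eta$ of the cyclic group $\Gamma/P$.
  Their multiplicities sum to zero, again because $m(\eta^{-1})=-m(\eta)$.
  Choose $c\in\widehat{\ZZ}^\times$ congruent to $p$ modulo
  $D\cdot\lvert\Gamma/P\rvert$. Then $\psi(c)=\psi(p)=1$, and so
  $m(\eta^p)=m(\eta)$. Theorem~\ref{thm:epsilon}(\ref{item:tame}) now yields
  \[ \sum_\eta m(\eta)e(\eta)
     =\frac1f\sum_{j=0}^{f-1}\sum_\eta m(\eta)\{x(\eta^{p^j})\}
     =\sum_\eta m(\eta)\{x(\eta)\}. \]
  As $F'/F$ is totally ramified, $x$ embeds the character group of $\Gamma/P$
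  into $\QQ/\ZZ$. Extend $m$ by zero. By~(\ref{eq:imaginary}) and
  Lemma~\ref{lem:class-number}, the sum lies in $h\ZZ$.
\end{proof}

\section{A finiteness obstruction}
\label{sec:obstruction}

Keep the notation $D,h,\psi$, and let $F$ be a local field whose residue
characteristic $p$ satisfies $\psi(p)=1$. Choose $v$ as before, and a
uniformizer $\pi$ of $F$. The field $F_1=F(\mu_D)$ is unramified over $F$, and
$F_1(\pi^{1/D})/F_1$ is totally ramified and cyclic of degree $D$. Choose a
faithful character $\lambda$ of its Galois group, and set
\[ \xi=\sum_{a\in(\ZZ/D)^\times}\psi(a)\lambda^a. \]

\begin{defn}\label{def:delta}
  The homomorphism $\delta_F\colon R(F)\rightarrow\QQ$ is given by
  \[ \delta_F(V)=s\bigl(\Psi(V\vert_{F_1}\tensor\xi)\bigr), \]
  where $\Psi$ is formed over $F_1$.
\end{defn}

\begin{proposition}\label{prop:obstruction}
  If $V\in R(F)$ is finite, then $\delta_F(V)\in h\ZZ$.
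\end{proposition}

\begin{proof}
  By Corollary~\ref{cor:twist} over $F_1$, one has
  $\Psi(V\vert_{F_1}\tensor\xi)=\Xi[\xi]$ for a finite class $\Xi$. The
  character $\xi$ satisfies~(\ref{eq:imaginary}), so Theorem~\ref{thm:slope}
  applies.
\end{proof}

Retracts are not subject to this constraint, as abelian varieties with complex
multiplication will show. Let $\zeta$ be a primitive $D$-th root of unity. A
CM type of $\QQ(\zeta)$ is a subset $\Phi\subset(\ZZ/D)^\times$ containing
exactly one element of each pair $\{a,-a\}$. Set
\[ c(\Phi)=\sum_{a\in\Phi}\psi(a). \]
Since $\psi$ is odd, the signs in this sum can be chosen freely. In
particular, there is a CM type with $c(\Phi)\in\{1,2\}$. For every $\Phi$
there is an abelian variety over a number field with complex multiplication by
$\ZZ[\zeta]$ of type $\Phi$. After enlarging the number field, it has good
reduction everywhere \cite{serre-tate}. An abelian variety with
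$\ZZ[\zeta]$-action over a finite field will be said to have {\em type\/}
$\Phi$ if, after a finite extension, it is a reduction of such an abelian
variety or of one of its Galois conjugates.

Let $B$ be an abelian variety with $\ZZ[\zeta]$-action over a field $k'$
containing a primitive $D$-th root of unity. Fix an isomorphism
$\mu_D(k')\cong\langle\zeta\rangle$. For $t\in k'^\times$, let $B_t$ be the
twist of $B$ by the Kummer character
$\Gal_{k'}\rightarrow\mu_D(k')\cong\langle\zeta\rangle\subset
\operatorname{Aut}(B)$ of $t$. The first $\ell$-adic cohomology of an abelian
variety $A$, as well as its class, is denoted $H^1(A)$.

\begin{lemma}\label{lem:cm}
  Suppose that $F=F_1$. Let $B$ be an abelian variety with $\ZZ[\zeta]$-action
  over $F$, having good reduction of type $\Phi$. Then
  \[ \delta_F(H^1(B_t))=
     \begin{cases}
       0 & \text{if }\val(t)\equiv0\bmod D,\\
       \pm c(\Phi) & \text{if }\val(t)\equiv1\bmod D.
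     \end{cases} \]
\end{lemma}

\begin{proof}
  Fix a primitive $D$-th root of unity in $\Lambda$. Then $H^1(B)$ is a sum of
  unramified characters $H_a$, for $a\in(\ZZ/D)^\times$, where $\zeta$ acts on
  $H_a$ by the $a$-th power of that root. The Shimura--Taniyama formula
  \cite[Lemme 5]{tate.honda} states that
  \[ s(H_a)=\frac{\lvert\Phi'\cap a\langle p\rangle\rvert}
                 {\lvert\langle p\rangle\rvert}, \]
  where $\langle p\rangle\subset(\ZZ/D)^\times$ is the subgroup generated by
  $p$. Here $\Phi'$ is a translate of $\Phi$, depending on the identifications
  made. Since $\psi(p)=1$, it follows that
  \[ \sum_a\psi(a)s(H_a)=c(\Phi')=\pm c(\Phi). \]

  Now $H^1(B_t)=\bigoplus_aH_a\tensor\lambda_t^a$, where $\lambda_t$ is the
  Kummer character of $t$ followed by an embedding of $\mu_D(F)$ into
  $\Lambda^\times$. If $D$ divides $\val(t)$, this representation is
  unramified. Every constituent of $\xi$ is ramified, so $\delta_F$ vanishes
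  on it. If $\val(t)\equiv1\bmod D$, then $\lambda_t$ agrees on inertia with
  $\lambda^b$ for some $b\in(\ZZ/D)^\times$. The character
  $H_a\tensor\lambda_t^a\lambda^{a'}$ is unramified precisely for $a'=-ab$. In
  that case its slope is $s(H_a)$, because $\lambda_t^a\lambda^{a'}$ has
  finite order. Thus
  $\delta_F(H^1(B_t))=\sum_a\psi(-ab)s(H_a)=\pm c(\Phi)$.
\end{proof}

Two auxiliary statements supply enough discriminants and enough places. The
first is well known \cite{yamamoto}; a proof is included for convenience.

\begin{lemma}\label{lem:discriminants}
  For every prime $p$ and every $m\geq2$ there is an imaginary quadratic field
  in which $p$ splits and whose class number is divisible by $m$.
\end{lemma}

\begin{proof}
  Let $M$ be a multiple of $m$, and let $x$ be an integer prime to $p$ with
  $0<x<p^{M/2}$. A root $\alpha$ of $T^2-xT+p^M$ generates an imaginary
  quadratic field in which $p$ splits, and $(\alpha)=\mathfrak{p}^M$ for a
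  prime $\mathfrak{p}$ above $p$. If the class of $\mathfrak{p}$ has order
  less than $M$, then $\alpha$ is a unit times $\beta^l$, for a prime
  $l\mid M$ and a generator $\beta$ of $\mathfrak{p}^{M/l}$. Up to
  conjugation, $\beta$ is determined by $l$ and by its trace, which has
  absolute value at most $2p^{M/4}$. Hence at most $6M(4p^{M/4}+1)$ values of
  $x$ arise in this way. For large $M$ some other value remains, and then
  $\mathfrak{p}$ has order $M$.
\end{proof}

\begin{lemma}\label{lem:places}
  Let $k$ be an infinite finitely generated field, $k_0$ a finite Galois
  extension of its prime field, and $k'=kk_0$. There are infinitely many
  embeddings $\iota\colon k'\rightarrow F$ into local fields such that
  $\iota(k)$ is dense in $F$, and such that the induced valuations on $k$ are
  pairwise inequivalent. In characteristic zero one may take $F=\QQ_p$ with
  pairwise distinct primes $p$.
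\end{lemma}

\begin{proof}
  In characteristic zero, $k'$ embeds into $\QQ_p$ for infinitely many $p$ by
  Cassels' theorem \cite{cassels}, and $\QQ$ is already dense.

  In characteristic $p$, write $k$ as the function field of a smooth integral
  variety $S$ over $\FF_p$ of dimension $r\geq1$. By the Lang--Weil estimates,
  infinitely many closed points $y\in S$ have a residue field $\kappa$
  containing a copy of $k_0$. For such a point choose regular parameters
  $u_1,\dotsc,u_r$, so that
  $\widehat{\OO}_{S,y}=\kappa[[u_1,\dotsc,u_r]]$. Send $u_1$ to $u$, and send
  $u_2,\dotsc,u_r$ to elements of $u\kappa[[u]]$ which together with $u$ are
  algebraically independent over $\kappa$. The resulting map
  $\OO_{S,y}\rightarrow\kappa[[u]]$ has dense image. It is injective, since
  its image has transcendence degree $r$. It extends to an embedding
  $k'\rightarrow\kappa((u))$. The induced valuation on $k$ has center $y$, so
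  distinct points give inequivalent valuations.
\end{proof}

\begin{theorem}\label{thm:main}
  Let $k$ be an infinite finitely generated field, and let $m,N\geq1$. There
  exist abelian varieties $A_1,\dotsc,A_N$ over $k$ with the following
  property. If $n_1,\dotsc,n_N$ are integers and $\sum_in_iH^1(A_i)$ lies in
  the image of
  \[ \HH\colon K_0(\Var_k)[\LL^{-1}]\rightarrow R(k), \]
  then every $n_i$ is divisible by $m$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:discriminants}, choose $D$ such that $2m\mid h$, and such
  that $\psi(p)=1$ if $k$ has characteristic $p>0$. Then $D>4$. Choose $\Phi$
  with $c=c(\Phi)\in\{1,2\}$. In characteristic zero, let $B$ be an abelian
  variety with complex multiplication by $\ZZ[\zeta]$ of type $\Phi$ and with
  good reduction everywhere, over a number field $k_0$ which is Galois over
  $\QQ$ and contains $\mu_D$. In characteristic $p$, let $B$ be of type $\Phi$
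  over a finite field $k_0$ of characteristic $p$ containing $\mu_D$. Set
  $k'=kk_0$, and regard $B$ as an abelian variety over $k'$.

  Choose $N$ embeddings $\iota_j\colon k'\rightarrow F^{(j)}$ as in
  Lemma~\ref{lem:places}. In characteristic zero, avoid the primes dividing
  $2D\ell$. The remaining primes satisfy $p\equiv1\bmod D$, because $\QQ_p$
  contains $\mu_D$. So in either characteristic $\delta_j=\delta_{F^{(j)}}$ is
  defined. It will be applied to elements of $R(k)$ by restriction along
  $\iota_j$.

  Consider the valuations $\val\circ\iota_j\circ\sigma$ on $k'$, for
  $1\leq j\leq N$ and $\sigma\in\Gal(k'/k)$. Each has value group $\ZZ$, and
  they are pairwise inequivalent. For different $j$ this holds already on $k$.
  For fixed $j$, an automorphism of $k'/k$ preserving $\val\circ\iota_j$ is
  continuous and fixes a dense subfield, so it is the identity. By weak
  approximation there are $t_1,\dotsc,t_N\in k'^\times$ such that
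  $\val(\iota_j\sigma t_i)$ equals $1$ if $j=i$ and $\sigma=1$, and equals $0$
  otherwise. Let $A_i$ be the Weil restriction
  \[ A_i=\Res_{k'/k}B_{t_i}. \]
  The base change of $A_i$ to $F^{(j)}$ is the product of the base changes of
  $B_{t_i}$ along the embeddings $\iota_j\sigma$. Along each of these, $B$ has
  good reduction of type $\Phi$. Lemma~\ref{lem:cm} shows that
  $\delta_j(H^1(A_i))$ is $\pm c$ for $i=j$, and zero otherwise.

  If $\sum_in_iH^1(A_i)$ is finite over $k$, it is finite over each $F^{(j)}$.
  Proposition~\ref{prop:obstruction} then gives $h\mid cn_j$. Since $2m\mid h$
  and $c\mid2$, it follows that $m\mid n_j$.
\end{proof}

\section{Grothendieck rings of motives}
\label{sec:motives}

The homomorphism $\chi$ is constructed in \cite{gillet-soule} in
characteristic zero, and in \cite{gillet-soule.2} in general. Passing to the
perfect closure of $k$ changes neither $\Mot_k$ nor $R(k)$. Over a perfect
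field, $\chi$ sends the quotient $X/G$ of a smooth projective variety by a
finite group to the $G$-invariant part of the motive of $X$. By
\cite{dejong}, such quotients generate $K_0(\Var_k)$ up to universal
homeomorphisms. Hence the composition of $\chi$ with the $\ell$-adic
realization $K_0(\Mot_k)\rightarrow R(k)$ is $\HH$. The motive of an abelian
variety $A$ has a retract $h^1(A)$ \cite{deninger-murre}, whose class is
realized as $-H^1(A)$.

\begin{corollary}\label{cor:motives}
  Let $k$ be an infinite finitely generated field. For all $m,N\geq1$, the
  cokernel of $\chi$ has a subgroup which is generated by classes of the form
  $[h^1(A)]$ and surjects onto $(\ZZ/m)^N$. In particular, the cokernel is not
  finitely generated. The same holds for motives modulo $\ell$-adic
  homological equivalence.
\end{corollary}

\begin{proof}
  Take $A_1,\dotsc,A_N$ as in Theorem~\ref{thm:main}. By realization, the
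  kernel of the map $\ZZ^N\rightarrow\operatorname{coker}\chi$ given by the
  classes $[h^1(A_i)]$ is contained in $m\ZZ^N$. The realization factors
  through homological motives.
\end{proof}

This proves Theorem~\ref{intro:main}. In the language of \cite{roendigs}, it
says that a finiteness obstruction does not vanish. Let
$\AAA_T^{\mathrm{ifin}}(k)$ be the Waldhausen $K$-theory of those motivic
$T$-spectra which are built from finitely many cells, and let
$\mathrm{DM}_{\mathrm{gm}}(k,\QQ)$ be Voevodsky's category of geometric
motives with rational coefficients.

\begin{corollary}\label{cor:wall}
  Let $k$ be a finitely generated field of characteristic zero. The
  homomorphism
  \[ \pi_0\AAA_T^{\mathrm{ifin}}(k)\rightarrow
     K_0\bigl(\mathrm{DM}_{\mathrm{gm}}(k,\QQ)\bigr) \]
  is not surjective. There is an abelian variety over $k$ whose rational
  motive has a retract that is not the rational motive of any $T$-spectrum
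  built from finitely many cells.
\end{corollary}

\begin{proof}
  By \cite[Theorem 5.4]{roendigs}, the ring $K_0(\Var_k)[\LL^{-1}]$ surjects
  onto $\pi_0\AAA_T^{\mathrm{ifin}}(k)$, with a smooth projective variety
  going to its suspension spectrum. The $\ell$-adic cohomology of a finite
  cell object therefore has a finite class. The retract $h^1(A_1)$ from
  Theorem~\ref{thm:main}, for $m=2$, does not.
\end{proof}

Over the rational numbers, the discriminant $-23$ gives an explicit example.
If $A$ is an abelian variety over $\QQ$ with good reduction at $p$, let
$a_p(A)$ be the trace of the geometric Frobenius at $p$ on $H^1(A)$.

\begin{theorem}\label{thm:rationals}
  There is an abelian variety $A$ of dimension $66$ over $\QQ$ with the
  following property. There exist no schemes $X,Y$ of finite type over $\ZZ$
  and no integer $j\geq0$ such that
  \[ p^ja_p(A)=\lvert X(\FF_p)\rvert-\lvert Y(\FF_p)\rvert \]
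  for all $p$ in a set of primes of density one.
\end{theorem}

\begin{proof}
  Let $K=\QQ(\sqrt{-23})$, so that $D=23$ and $h=3$. Its Hilbert class field
  $H$ has degree $6$ over $\QQ$. The prime $59=6^2+23$ splits into principal
  primes in $K$, and hence splits completely in $H$. Let $E$ be an elliptic
  curve over $H$ with complex multiplication by $\OO_K$. Inertia groups away
  from $\ell$ act on $H^1(E)$ through $\OO_K^\times=\{\pm1\}$
  \cite{serre-tate}. Take $\ell\neq59$. After a quadratic twist, $E$ has good
  reduction at the six places above $59$.

  The ring $\ZZ[\zeta]$ is a projective $\OO_K$-module of rank $11$, and
  $B=E\tensor_{\OO_K}\ZZ[\zeta]$ is an abelian variety of dimension $11$ over
  $H$. Its CM type $\Phi$ is a coset of $\ker\psi$, so $c(\Phi)=\pm11$. Choose
  $t\in H^\times$ of valuation one at one place above $59$, and of valuation
  zero at the other five. Regard $\zeta$ as an element of $\bar H$, and let
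  $\sigma\in\Gal_H$ act on $\ZZ[\zeta]$ by
  \[ z\mapsto\frac{\sigma(t^{1/23})}{t^{1/23}}\,\sigma(z). \]
  This action is $\OO_K$-linear, and so defines a twist $B'$ of $B$ over $H$.
  Over $H(\mu_{23})$ it becomes $B_t$. Set $A=\Res_{H/\QQ}B'$. Over $\QQ_{59}$
  it is the product of the six base changes of $B'$. Lemma~\ref{lem:cm},
  applied over $\QQ_{59}(\mu_{23})$, gives
  \[ \delta_{\QQ_{59}}(H^1(A))=\pm11\notin3\ZZ. \]
  By Proposition~\ref{prop:obstruction}, the class $H^1(A)$ is not finite.

  Suppose that $X$, $Y$ and $j$ exist. After stratifying, $X$ and $Y$ may be
  taken separated. By generic base change and the trace formula, the virtual
  representations $\LL^jH^1(A)$ and $\HH(X_\QQ)-\HH(Y_\QQ)$ have the same
  Frobenius traces on a set of primes of density one. Both are unramified
  outside a finite set of primes. By Chebotarev's theorem they have the same
  character, and hence are equal in $R(\QQ)$. This makes $H^1(A)$ finite, a
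  contradiction.
\end{proof}

Theorem~\ref{intro:rationals} follows by comparing the coefficients of
$p^{-s}$ in the two Dirichlet series and clearing denominators. The
obstruction also applies to some fields which are not finitely generated, such
as $\CC(t)$.

\begin{corollary}\label{cor:function-fields}
  Let $k$ be the function field of a variety of positive dimension over an
  algebraically closed field $C$ of characteristic zero. Then $\chi$ is not
  surjective.
\end{corollary}

\begin{proof}
  Take $D=23$ and $c(\Phi)=1$, and let $B$ over $k_0\subset C$ be as in the
  proof of Theorem~\ref{thm:main}. Write $k=C(S)$ with $S$ smooth and
  integral. After shrinking $S$, choose a point $y\in S(C)$ and \'etale
  coordinates $t=u_1,\dotsc,u_r$ on $S$ vanishing at $y$. Suppose that
  $[h^1(B_t)]$ lies in the image of $\chi$. This relation involves finitely
  many varieties and cycles. So it holds already over $k_1(S_1)$, where
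  $k_1\subset C$ is a finitely generated field containing $k_0$, and $S_1$ is
  a model of $S$ over $k_1$ on which $y$ and the $u_i$ are defined.

  Embed $k_1$ into $\QQ_p$ with $p\nmid2D\ell$ \cite{cassels}. By the inverse
  function theorem, $S_1(\QQ_p)$ contains points with any prescribed
  sufficiently small coordinates. Choose them algebraically independent over
  $k_1$, with $\val(t)\equiv1\bmod D$. This gives an embedding
  $k_1(S_1)\rightarrow\QQ_p$, along which $H^1(B_t)$ is finite. But
  $\delta_{\QQ_p}(H^1(B_t))=\pm1$ by Lemma~\ref{lem:cm}, contradicting
  Proposition~\ref{prop:obstruction}.
\end{proof}

\begin{remark}\label{rem:limits}
  The invariant $\delta_F$ depends on ramification, and the twist $B_t$
  becomes $B$ once a $D$-th root of $t$ is adjoined. The argument therefore
  does not decide whether $\chi$ is surjective over a finite field or over an
  algebraically closed field. It also uses the $\ell$-adic realization. For
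  motives modulo numerical equivalence, Corollary~\ref{cor:motives} is
  obtained only under the standard conjecture that numerical and homological
  equivalence agree.
\end{remark}

\end{document}
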